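\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}{Assumption}
\theoremstyle{definition}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{ex}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\Ball}{\mathsf B}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Langevin diffusion under a one-sided Hessian bound]{Entropic convergence of the Langevin diffusion under a one-sided Hessian bound.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
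Cattiaux, Guillin, Monmarch\'e and Zhang proved that the kinetic Langevin diffusion converges exponentially fast in entropy under a two-sided growth condition on the Hessian of the potential $U$ and a weighted log-Sobolev inequality on phase space. We show that a lower bound on the Hessian and an inequality for the position marginal are enough. When $\na^2U\ge -K$, exponential convergence in entropy is equivalent to the usual log-Sobolev inequality. With log-Sobolev constant $\rho$ and friction $\gamma$, the rate is at least a universal constant times $\gamma\rho/(\rho+K+\gamma^2)$. This removes the restriction $K<\rho$ in recent work of Li and Lu. We also show that the Hessian condition cannot be relaxed by any unbounded factor. In particular, a log-Sobolev inequality alone does not imply exponential convergence in entropy.
\end{abstract}

\maketitle

\textit{Key words:} Langevin diffusion, entropy, hypocoercivity, hypercontractivity, weighted logarithmic Sobolev inequality, optimal transport.

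\section{Settings and main results.}

Fix a smooth potential $U:\R^d\to[1,\infty)$ with $Z_1=\int e^{-U}\dd x<\infty$, and put $H(x,y)=U(x)+\frac12|y|^2$. The Gibbs measure is $\mu=\mu_1\otimes\mu_2$, where $\mu_1=Z_1^{-1}e^{-U}\dd x$ and $\mu_2$ is the standard Gaussian measure. The Langevin diffusion with friction $\gamma>0$,
\[
\dd x_t=y_t\dd t,\qquad \dd y_t=-\na U(x_t)\dd t-\gamma y_t\dd t+\sqrt{2\gamma}\dd W_t ,
\]
does not explode and leaves $\mu$ invariant. If its initial law is $f\mu$, its law at time $t$ is $(P_tf)\mu$, where $P_t=e^{tL}$ and
\[
L=-\cT-\gamma\na_y^*\na_y,\qquad \cT=y\cdot\na_x-\na U\cdot\na_y,\qquad \na_y^*=(y-\na_y)\cdot{}\ .
\]
The transition semigroup $P_t^*$ is conjugate to $P_t$ by $y\mapsto-y$. By hypoellipticity, $P_tf$ is smooth on $\{t>0\}$ for bounded $f$. By Girsanov's theorem, $P_t$ has an almost everywhere positive kernel with respect to $\mu$ (see \cite{Wu}).

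We study the contraction coefficient
\[
\alpha(t)=\sup\frac{\Ent_\mu(P_tf)}{\Ent_\mu(f)},\qquad \Ent_\mu(f)=\int f\ln f\dd\mu-\int f\dd\mu\,\ln\int f\dd\mu ,
\]
where the supremum is over probability densities with finite nonzero entropy. Since $\alpha\le1$ and $\alpha(t+s)\le\alpha(t)\alpha(s)$, either $\alpha\equiv1$ or $\alpha$ decays exponentially. In the second case we speak of \emph{exponential convergence in entropy}. We say that $\mu_1$ satisfies LSI($\rho$) if $\Ent_{\mu_1}(g^2)\le\frac2\rho\int|\na g|^2\dd\mu_1$ for all bounded Lipschitz $g$.

\medskip

Villani \cite{Villani} proved exponential convergence in entropy when $\mu_1$ satisfies a log-Sobolev inequality and $\na^2U$ is bounded. His $\mathbb L^2$ theorem needs only a Poincar\'e inequality and
\begin{equation}\label{eqVillani}
|\na^2U|\le C(1+|\na U|),
\end{equation}
and he raised the problem of relaxing the boundedness assumption for the entropy. Cattiaux, Guillin, Monmarch\'e and Zhang \cite[Theorem 1]{CGMZ} obtained an explicit, dimension-dependent rate when, for some $\eta\ge0$,
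\begin{gather}
|\na^2U|\le KU^{2\eta},\label{eqCGMZ1}\\
\Ent_\mu(g^2)\le C\int\big(H^{-2\eta}|\na_xg|^2+|\na_yg|^2\big)\dd\mu\quad\text{for all smooth }g.\label{eqCGMZ2}
\end{gather}

Recently Lu \cite{Lu} introduced a corrector built from the Brenier map and obtained the optimal rate $\sqrt\rho$ for convex potentials. Li and Lu proved hypercontractivity in the convex case \cite{LL1}. In \cite{LL2} they extended the entropy decay to $\na^2U\ge-K$, provided that $\mu_1$ satisfies Talagrand's inequality with a constant $\rho>K$. Their rate is of order $(1-K/\rho)^2\min(\gamma,\rho/\gamma)$. The same restriction $K<\rho$ appears for randomized Hamiltonian Monte Carlo in the work of Monmarch\'e and Wang \cite{MW}, who also expect a log-Sobolev inequality to be necessary. This restriction excludes, for instance, deep double wells. For arbitrary $K$, dimension-free rates are known in $\mathbb L^2$ \cite{CLW}. A result of Lu and Luo, described in \cite[Section 2.1]{YWZ}, treats the R\'enyi divergence of order $2$, at a rate that depends on the initial law.

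\medskip

Our first result covers every potential whose Hessian is bounded from below.

\begin{thm}\label{ThmMain}
Assume that $\na^2U\ge-K$ for some $K\ge0$.
\begin{enumerate}
\item Suppose that $\mu_1$ satisfies {\rm LSI($\rho$)}. For $0<T\le\rho^{-1/2}$ let
\[
\kappa=\frac{\gamma\rho T^3}{1000\,\big(1+(K+\gamma^2)T^2\big)} .
\]
Then $\alpha(T)\le(1+\kappa)^{-1}$, and $P_T$ is a contraction from $\mathbb L^{\frac{2+\kappa}{1+\kappa}}(\mu)$ to $\mathbb L^{2+\kappa}(\mu)$. In particular, for every probability density $f$ and every $t\ge0$,
\begin{equation}\label{eqRate}
\Ent_\mu(P_tf)\le2\exp\Big(-\frac{\gamma\rho\,t}{1001\,(\rho+K+\gamma^2)}\Big)\Ent_\mu(f).
\end{equation}
\item Conversely, if $\alpha(T)<1$ for some $T>0$, then $\mu_1$ satisfies {\rm LSI($\rho$)} with
\[
\rho=\big(1-\alpha(T)\big)\frac{K}{\sinh^2(\sqrt K\,T)},
\]
where the fraction means $T^{-2}$ if $K=0$.
\end{enumerate}
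\end{thm}

The rate in \eqref{eqRate} has the same form as the $\mathbb L^2$ rate of \cite{CLW}. The two parts of the theorem also match each other. If $\rho$ is the optimal log-Sobolev constant and $\gamma^2\ge K+\rho$, they give, for every such potential,
\[
\frac{\rho}{3001\,\gamma^2}\le1-\alpha(1/\gamma)\le\frac{1.4\,\rho}{\gamma^2}.
\]

Next we allow the Hessian to be unbounded from below. Let $w:[1,\infty)\to[1,\infty)$ be nondecreasing, with $w(1)=1$ and $w(E)/E$ nonincreasing. The model is $w(E)=E^{2\eta}$ with $0\le\eta\le\frac12$.

\begin{hyp}\label{Hyp1}
There is $K\ge0$ such that $\na^2U\ge-Kw(U)$.
\end{hyp}

\begin{hyp}\label{Hyp2}
There is $\rho>0$ such that, for all bounded Lipschitz $g$ on $\R^d$,
\[
\Ent_{\mu_1}(g^2)\le\frac2\rho\int\frac{|\na g|^2}{w(U)}\dd\mu_1 .
\]
\end{hyp}

\begin{thm}\label{ThmWeight}
Under Assumptions \ref{Hyp1} and \ref{Hyp2}, for every $\gamma>0$ there is $t_0>0$ such that $P_{t_0}$ is a contraction from $\mathbb L^2(\mu)$ to $\mathbb L^4(\mu)$ and $\alpha(t_0)\le2/3$. In particular, exponential convergence in entropy holds.
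\end{thm}

For $\eta\le\frac12$, \eqref{eqCGMZ1} implies Assumption \ref{Hyp1}, and \eqref{eqCGMZ2} applied to functions of $x$ implies Assumption \ref{Hyp2}. For $\eta>\frac12$, no potential satisfies both \eqref{eqCGMZ1} and \eqref{eqCGMZ2} (Remark \ref{RmqEta}). So Theorem \ref{ThmWeight} applies to all the potentials of \cite[Theorem 1]{CGMZ}, and it needs no upper bound on $\na^2U$. It also shows that a weighted inequality for $\mu_1$ suffices. From such an inequality, \cite[Section 4]{CGMZ} could only reach functionals of the type $\int f\ln^{1/2}f\dd\mu$. Our proof ends with a compactness argument, so, unlike Theorem \ref{ThmMain} and \cite{CGMZ}, it gives no explicit rate.

It is natural to hope that the Hessian condition can be dropped altogether. In fact it cannot be weakened by any unbounded factor.

\begin{thm}\label{ThmCounter}
Let $d\ge3$ and $0\le\eta<\frac12$, or let $d=2$ and $\eta=0$. Let $\Lambda:\R_+\to[1,\infty)$ tend to infinity. There is a smooth potential $U\ge1$ which satisfies \eqref{eqVillani}, \eqref{eqCGMZ2} and
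\[
|\na^2U(x)|\le\Lambda(|x|)\,U(x)^{2\eta}\quad\text{outside a compact set},
\]
and for which $\alpha(t)=1$ for all $t\ge0$ and all $\gamma>0$.
\end{thm}

For $\eta=0$, the measure $\mu_1$ satisfies a log-Sobolev inequality and the Hessian grows as slowly as we please. Thus the entropic analogue of Villani's $\mathbb L^2$ theorem is false in every dimension $d\ge2$.

\medskip

Our method builds on the following earlier ideas. Testing the momentum equation against a Brenier displacement, and controlling the stress term by the velocity entropy, is due to Lu \cite{Lu}. General time-independent target measures appear in \cite{LL2}. Space-time log-Sobolev inequalities, and their use for hypercontractivity, come from \cite{LL1}, after the $\mathbb L^2$ theory of \cite{AAMN,CLW}.

We make two changes. First, we use a single Brenier map in the variables $(t,x)$, as Serre \cite{Serre} does for divergence-free positive tensors. No family of transport maps has to be differentiated in time, and the argument can be localized. Second, we do not transport to equilibrium, but to a nearby measure with smaller entropy. Over a short distance, the gain in entropy exceeds the loss due to non-convexity, whatever the value of $K$.

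Section \ref{SecMain} proves Theorem \ref{ThmMain} and Section \ref{SecWeight} proves Theorem \ref{ThmWeight}. Section \ref{SecRem} contains the proof of Theorem \ref{ThmCounter} and some examples.

\section{Proof of Theorem \ref{ThmMain}.}\label{SecMain}

We write $\KL$ for the relative entropy of two measures and $W_2$ for the quadratic Wasserstein distance. We identify absolutely continuous measures with their Lebesgue densities. The Gaussian log-Sobolev inequality, the Bakry--\'Emery criterion, tensorization and Herbst's argument can be found in \cite{BGL}.

If $\mu_1$ satisfies a log-Sobolev inequality, then $\int e^{c|x|^2}\dd\mu_1<\infty$ for some $c>0$. For $a\in(0,1)$ we have $e^{-aU}\le e^{-U+c|x|^2}+e^{-ac|x|^2}$, as one sees by comparing $U$ with $c|x|^2$. Hence
\begin{equation}\label{eqInt}
\int|x|^2\dd\mu_1<\infty,\qquad\int e^{aU}\dd\mu_1<\infty\quad\text{for all }a<1 .
\end{equation}
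We assume \eqref{eqInt} in the next three subsections.

\subsection{A transport inequality in space-time.}

For a positive definite $n\times n$ matrix $S$, put
\[
Q(S)=\tr S-n-\ln\det S\ge0 .
\]
Let $m$ and $\nu$ be bounded probability densities on $\R^n$, where $m$ has a finite second moment and $\nu$ has compact support. By Brenier's theorem, some convex function $\Psi$ has a gradient that pushes $m$ to $\nu$. Since $\nu$ has compact support, we may take $\Psi$ globally Lipschitz. By \cite{McCann}, its almost everywhere defined Hessian satisfies
\begin{equation}\label{eqMA}
m=\nu(\na\Psi)\det\na^2\Psi\qquad m\text{-a.e.}
\end{equation}
We call $B(z)=z-\na\Psi(z)$ the \emph{displacement} from $m$ to $\nu$. It satisfies $\int|B|^2m=W_2^2(m,\nu)$. For $S=\mathrm{Id}$, the next lemma is the argument of \cite{CE}.

\begin{lem}\label{LemStatic}
Let $S$ be a measurable field of positive definite matrices with $\int Q(S)\,m<\infty$. Suppose that $j=\operatorname{div}(mS)$, in the sense of distributions, is locally integrable. If $G\in\mathbb L^1(\R^n)$ and $j\cdot B\le G$ a.e., then
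\[
\int m\ln m-\int\nu\ln\nu\le\int Q(S)\,m+\int G .
\]
\end{lem}

\begin{proof}
Since $\tr S\le2Q(S)+2n$, both $\tr S$ and $\ln\det S$ are $m$-integrable. Let $\Psi_\eps$ be a mollification of $\Psi$ and $B_\eps=z-\na\Psi_\eps$. Let $\zeta\in C_c^\infty$ satisfy $0\le\zeta\le1$ and equal $1$ near $0$. Testing $\operatorname{div}(mS)=j$ against $\zeta B_\eps$ gives
\[
\int\zeta\tr(S\na^2\Psi_\eps)\,m=\int\zeta\tr(S)\,m+\int(S\na\zeta\cdot B_\eps)\,m+\int\zeta\,j\cdot B_\eps .
\]
As $\eps\to0$, $B_\eps\to B$ a.e.\ and locally boundedly, and $0\le\na^2\Psi_\eps\to\na^2\Psi$ a.e. By Fatou's lemma,
\[
\int\zeta\tr(S\na^2\Psi)\,m\le\int\zeta\tr(S)\,m+\int(S\na\zeta\cdot B)\,m+\int\zeta G .
\]
Replace $\zeta$ by $\zeta(\cdot/R)$ and let $R\to\infty$. The middle term tends to $0$ by dominated convergence, because $B$ has linear growth. So $\int\tr(S\na^2\Psi)\,m\le\int\tr(S)\,m+\int G$.

Now apply $\lambda\ge1+\ln\lambda$ to the eigenvalues of $S^{1/2}\na^2\Psi\,S^{1/2}$. With \eqref{eqMA}, this gives
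\[
\tr(S\na^2\Psi)\ge n+\ln\det S+\ln m-\ln\nu(\na\Psi)\qquad m\text{-a.e.}
\]
Integrating against $m$ proves the lemma.
\end{proof}

By a \emph{path} on $[0,T]$ we mean a pair $(F,\xi)$, smooth on $(0,T)\times\R^{2d}$, with the following properties. The function $F$ lies between two positive constants, each $F_t$ is a probability density for $\mu$, the field $\xi$ takes values in $\R^d$, and
\begin{equation}\label{eqPath}
(\partial_t+\cT)F=\na_y^*(F\xi),\qquad\cD:=\tfrac12\av{\gamma|\na_y\ln F|^2+\gamma^{-1}|\xi|^2}<\infty .
\end{equation}
Here $\av{\phi}=\int_0^T\!\int\phi F\dd\mu\dd t$. We average in time with the probability density
\[
\theta(t)=\frac2T\sin^2\Big(\frac{\pi t}T\Big)\mathbf 1_{(0,T)}(t).
\]
On $(0,T)$ it satisfies
\begin{equation}\label{eqTheta}
\theta\le\frac2T,\qquad\frac{\theta'^2}\theta\le\frac{8\pi^2}{T^3},\qquad(-\ln\theta)''\ge\frac{2\pi^2}{T^2}.
\end{equation}

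\begin{lem}\label{LemKin}
Let $(F,\xi)$ be a path. Let $\chi(x,y)$ be either the constant $1$, or a nonzero, nonnegative, smooth function with compact support. Let $m$ be the $(t,x)$-marginal of the probability measure $\av{\theta\chi}^{-1}\theta\chi F\dd t\dd\mu$.

Let $\nu$ be a bounded probability density on $\R^{1+d}$ with compact support, and let $B=(B_0,b)\in\R\times\R^d$ be the displacement from $m$ to $\nu$. If $\Gamma\in\mathbb L^1(m)$ and $-\na U\cdot b\le\Gamma$ holds $m$-a.e., then
\begin{align*}
\av{\theta\chi}\Big(\int m\ln m-\int\nu\ln\nu-\int\Gamma m\Big)\le{}&\av{\theta\chi\,|\na_y\ln(\chi F)|^2}+\av{\theta\chi\,\xi\cdot b}\\
&+\av{(B_0+y\cdot b)\,(\theta'\chi+\theta\,\cT\chi+\theta\,\xi\cdot\na_y\chi)} .
\end{align*}
\end{lem}

\begin{proof}
Put $\bar y=(1,y)$. Where $m>0$, let $\sigma_{t,x}$ be the conditional law of $y$ given $(t,x)$, with mean $u$ and covariance $\Sigma$, and let $S=\int\bar y\otimes\bar y\dd\sigma_{t,x}$. Elsewhere put $S=\mathrm{Id}$. Where $m>0$ we have $\det S=\det\Sigma$, so
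\[
Q(S)=|u|^2+\tr\Sigma-d-\ln\det\Sigma\le2\KL(\sigma_{t,x}|\mu_2)\le\int|\na_y\ln(\chi F)|^2\dd\sigma_{t,x}.
\]
The first inequality holds because, for given mean and covariance, $\KL(\cdot|\mu_2)$ is minimized by the Gaussian law. The second is the Gaussian log-Sobolev inequality.

The weak form of \eqref{eqPath} is $\av{(\partial_t+\cT+\xi\cdot\na_y)\phi}=0$. Take $\phi=\theta\chi\,\bar y\cdot A$ with $A=(A_0,a)\in C_c^\infty(\R^{1+d};\R^{1+d})$. This is justified by cutoffs in $t$ and $y$, since $F$ is bounded, $\cD<\infty$, and $\theta$ vanishes at $0$ and $T$. We obtain $\int\tr(S\na A)\,m=-\int j\cdot A$, where the locally integrable field $j$ is defined by
\[
\av{\theta\chi}\int j\cdot A=\av{\theta\chi\,(\xi-\na U)\cdot a}+\av{(\bar y\cdot A)(\theta'\chi+\theta\,\cT\chi+\theta\,\xi\cdot\na_y\chi)}.
\]
Both integrands vanish where $m=0$, because $\na\chi=0$ wherever $\chi=0$. Define $G$ from $j\cdot B$ by replacing $-\na U\cdot b$ with $\Gamma$. It is integrable because $B$ has linear growth. Lemma \ref{LemStatic} gives the result.
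\end{proof}

\subsection{The space-time log-Sobolev inequality.}

\begin{prop}\label{PropST}
Under the assumptions of Theorem \ref{ThmMain}(1), every path on $[0,T]$ satisfies
\[
\int\theta(t)\Ent_\mu(F_t)\dd t\le\cD/\kappa .
\]
\end{prop}

\begin{proof}
Put $\cI=2\cD/(\gamma T)$, so that $\av{|\na_y\ln F|^2}\le T\cI$ and $\av{|\xi|^2}\le\gamma^2T\cI$. Define $s>0$ by
\[
s^{-1}=2K+4\gamma^2+16\pi^2T^{-2}.
\]
On the convex set $\Omega=(0,T)\times\R^d$, the measure $\Pi=\theta\dd t\otimes\mu_1$ has potential $V=U-\ln\theta$, and $\na^2V\ge-K$. By \eqref{eqTheta}, the Bakry--\'Emery criterion and tensorization, $\Pi$ satisfies LSI($\rho$).

Take $\chi=1$ in Lemma \ref{LemKin}. The chain rule for entropy and the Gaussian log-Sobolev inequality give
\begin{equation}\label{eqChain}
\int\theta\Ent_\mu(F_t)\dd t\le\KL(m|\Pi)+\tfrac12\av{\theta|\na_y\ln F|^2}\le\KL(m|\Pi)+\cI .
\end{equation}
Let $\nu$ be bounded with compact support in $\Omega$. Since $\na^2V\ge-K$,
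\[
-\na U\cdot b\le\Gamma:=V(\na\Psi)-V+\frac K2|B|^2-\frac{\theta'}\theta B_0 .
\]
With this choice the terms $\av{\theta'B_0}$ cancel in Lemma \ref{LemKin}. Also $\av{\theta'b\cdot y}=\av{\theta'b\cdot\na_y\ln F}$, by Gaussian integration by parts. Young's inequality and \eqref{eqTheta} then give
\begin{align*}
\KL(m|\Pi)-\KL(\nu|\Pi)&\le2\cI+\frac K2W_2^2(m,\nu)+\av{b\cdot(\theta\xi+\theta'\na_y\ln F)}\\
&\le2\cI+\Big(\frac K2+\frac1{4s}\Big)W_2^2(m,\nu)+s\Big(4\gamma^2+\frac{16\pi^2}{T^2}\Big)\cI .
\end{align*}
By the choice of $s$,
\begin{equation}\label{eqCompare}
\KL(m|\Pi)-\KL(\nu|\Pi)\le3\cI+\frac1{2s}W_2^2(m,\nu).
\end{equation}
This extends to every $\nu$ with finite second moment and $\KL(\nu|\Pi)<\infty$. Indeed, restrict $\nu$ to $\{\nu\le k\}\cap\Omega_k$, where the compact sets $\Omega_k$ increase to $\Omega$, normalize, and let $k\to\infty$.

We now choose $\nu$. Let $(m_r)_{r\ge0}$ be the overdamped Fokker--Planck flow with equilibrium $\Pi$, started at $m$. Extended by $+\infty$ outside $\Omega$, the potential $V$ is lower semicontinuous and semiconvex. So this flow exists, and both $-\frac{\dd}{\dd r}\KL(m_r|\Pi)$ and its squared $W_2$-speed equal the Fisher information of $m_r$ relative to $\Pi$ \cite[Sections 10.4 and 11.2]{AGS}. Put $D=\KL(m|\Pi)-\KL(m_s|\Pi)$. The Cauchy--Schwarz inequality and LSI($\rho$) give
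\[
W_2^2(m,m_s)\le sD,\qquad D\ge(1-e^{-2\rho s})\KL(m|\Pi)\ge\frac{2\rho s}{1+2\rho s}\KL(m|\Pi).
\]
With $\nu=m_s$, \eqref{eqCompare} yields $D\le6\cI$. By \eqref{eqChain} and $\rho T^2\le1$,
\[
\int\theta\Ent_\mu(F_t)\dd t\le\Big(7+\frac3{\rho s}\Big)\cI\le\frac{2\big(7+48\pi^2+(6K+12\gamma^2)T^2\big)}{\gamma\rho T^3}\,\cD\le\frac\cD\kappa .\qedhere
\]
\end{proof}

\subsection{From paths to the semigroup.}

The next lemma is the forward--backward interpolation of Li and Lu \cite{LL1}, with an additive defect that we shall need in Section \ref{SecWeight}.

\begin{lem}\label{LemInterp}
Let $T,\kappa>0$ and $C_0\ge0$. Suppose that every path on $[0,T]$ satisfies
\[
\int\theta\Ent_\mu(F_t)\dd t\le\cD/\kappa+C_0 .
\]
Then $\|P_Tf\|_{2+\kappa}\le e^{C_0}\|f\|_p$ with $p=\frac{2+\kappa}{1+\kappa}$. If $C_0=0$, then also $\alpha(T)\le(1+\kappa)^{-1}$.
\end{lem}

\begin{proof}
Let $f$ and $g$ lie between positive constants, with $\int gP_Tf\dd\mu=1$. Put $f_t=P_tf$, $g_t=P^*_{T-t}g$ and $F_t=f_tg_t$. For smooth $\Phi$,
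\begin{equation}\label{eqPhi}
(\partial_t+\cT)\big(g_t\Phi(f_t)\big)=\gamma\na_y^*\big(\Phi(f_t)\na_yg_t-g_t\na_y\Phi(f_t)\big)-\gamma g_t\Phi''(f_t)|\na_yf_t|^2 .
\end{equation}
We integrate this against the compactly supported functions $\zeta_R=\zeta(H/R)\zeta(|x|/R)$, where $\zeta$ is a cutoff equal to $1$ near $0$. Since $\cT H=0$, the functions $\cT\zeta_R$, $\na_y\zeta_R$ and $\na_y^*\na_y\zeta_R$ tend to $0$ in $\mathbb L^2(\mu)$.

First use \eqref{eqPhi} with $1$ in place of $g$ and $\Phi(u)=u^2$. This shows that $\na_yf_t\in\mathbb L^2(\dd t\otimes\mu)$, and by symmetry the same holds for $g_t$. The choice $\Phi(u)=u$ then shows that $F$ is a path, with $\xi=\gamma\na_y\ln(g_t/f_t)$ and
\[
\cD=\gamma\av{|\na_y\ln f_t|^2+|\na_y\ln g_t|^2}.
\]
Let $A_f(t)=\int F_t\ln f_t\dd\mu$ and $A_g(t)=\int F_t\ln g_t\dd\mu$. The choice $\Phi(u)=u\ln u$, and the symmetric computation for $g$, give
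\[
A_f'=-\gamma\int F_t|\na_y\ln f_t|^2\dd\mu,\qquad A_g'=\gamma\int F_t|\na_y\ln g_t|^2\dd\mu
\]
in integrated form on $[0,T]$. Hence
\[
\cD=A_f(0)-A_f(T)+A_g(T)-A_g(0),\qquad\Ent_\mu(F_t)=A_f(t)+A_g(t)\ge A_f(T)+A_g(0).
\]
The assumption therefore implies
\begin{equation}\label{eqEnds}
A_f(T)+A_g(0)\le\cD/\kappa+C_0 .
\end{equation}

If $g=1$ and $C_0=0$, this reads $(1+\kappa)\Ent_\mu(P_Tf)\le\Ent_\mu(f)$. It extends to all densities by truncation of $f$ and lower semicontinuity of the entropy.

In general, \eqref{eqEnds} shows that $\mathcal E=\Ent_\mu(F_0)+\Ent_\mu(F_T)$ is at most $(1+2/\kappa)\cD+2C_0$. So
\[
A_f(0)+A_g(T)=\tfrac12(\mathcal E+\cD)\ge\mathcal E/p-C_0 .
\]
The variational formula for entropy gives $A_f(0)+A_g(T)\le\mathcal E/p+\ln(\|f\|_p\|g\|_p)$. Thus $\int gP_Tf\dd\mu=1\le e^{C_0}\|f\|_p\|g\|_p$. The norm bound follows by homogeneity, approximation and duality.
\end{proof}

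\begin{proof}[Proof of Theorem \ref{ThmMain}(1)]
Combine Proposition \ref{PropST} and Lemma \ref{LemInterp}. For \eqref{eqRate}, take $T=\rho^{-1/2}$. Then
\[
\kappa=\frac{\gamma\sqrt\rho}{1000(\rho+K+\gamma^2)}\le\frac1{2000},\qquad\alpha(t)\le(1+\kappa)^{1-t/T},
\]
and we conclude with $\ln(1+\kappa)\ge\kappa/(1+\kappa)$.
\end{proof}

\subsection{The converse.}

\begin{proof}[Proof of Theorem \ref{ThmMain}(2)]
Let $f$ be a bounded probability density. Let $q_t\mu_1$ be the law of $x_t$, and let $u_t(x)$ be the conditional mean of $y_t$ given $x_t=x$. The curve $q_t\mu_1$ solves the continuity equation with velocity $u_t$. So, by \cite[Theorem 8.3.1]{AGS},
\[
W_2(q_0\mu_1,q_t\mu_1)\le\ell(t):=\int_0^t\|u_r\|_{\mathbb L^2(q_r\mu_1)}\dd r .
\]
A law with mean $u$ has entropy at least $|u|^2/2$ relative to $\mu_2$. Hence
\begin{equation}\label{eqSpeed}
\ell'(t)^2\le2\big(\Ent_\mu(P_tf)-\Ent_{\mu_1}(q_t)\big).
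\end{equation}
Since $\alpha$ decays exponentially, $\ell$ is bounded and $q_t\mu_1\to\mu_1$. Taking $f$ with compact support, we see that $\mu_1$ has a finite second moment.

Now take $f=q(x)$ smooth, positive and constant outside a compact set. Put $I=\int|\na q|^2/q\dd\mu_1$. The HWI inequality \cite[Corollary 20.13]{VillaniOT} states that, when $\na^2U\ge-K$,
\[
D(t):=\Ent_{\mu_1}(q)-\Ent_{\mu_1}(q_t)\le\sqrt I\,W_2(q\mu_1,q_t\mu_1)+\frac K2W_2^2(q\mu_1,q_t\mu_1).
\]
With \eqref{eqSpeed} and $\Ent_\mu(P_tq)\le\Ent_{\mu_1}(q)$, this gives
\[
\ell'^2\le2D\le2\sqrt I\,\ell+K\ell^2 .
\]
For $K>0$, separation of variables gives $\ell(t)\le\sqrt I\,(\cosh(\sqrt Kt)-1)/K$. Therefore
\[
\big(1-\alpha(T)\big)\Ent_{\mu_1}(q)\le\Ent_\mu(q)-\Ent_\mu(P_Tq)\le D(T)\le\frac{\sinh^2(\sqrt KT)}{2K}\,I .
\]
By approximation, this is the stated log-Sobolev inequality. The case $K=0$ follows by letting $K\downarrow0$.
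\end{proof}

\section{Weighted inequalities: proof of Theorem \ref{ThmWeight}.}\label{SecWeight}

We work under Assumptions \ref{Hyp1} and \ref{Hyp2}, and we may suppose $K\ge1$. Since $w\ge1$, $\mu_1$ satisfies LSI($\rho$), so \eqref{eqInt} holds. Fix $\eps>0$ with $100K\sqrt\eps\le1$ and $128e\,\eps<\rho$, and put
\[
\delta=\eps^{3/2},\qquad R(E)=\eps\sqrt{E/w(E)}\quad(E\ge1).
\]
Then $K\eps^2\le\delta/100$, the function $R$ is nondecreasing, and $\eps\le R(E)\le\eps\sqrt E$. We write $\Ball(x,r)$ for closed balls. Constants $c$ and $C$ may depend on $U,w,K,\rho,\gamma,d$ and $\eps$.

We first show that, within distance $R(E)$ of a point of energy $E$, the potential drops by a fraction of order $\delta$ on a set that is not too small. Over this distance, non-convexity costs only a fraction of order $K\eps^2$. We then apply Lemma \ref{LemKin} in cells of size $R(E)$.

\subsection{The shape of the potential.}

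\begin{lem}\label{LemSeg}
If $U(x),U(x')\le E$ and $|x-x'|\le2R(E)$, then
\[
U\Big(\frac{x+x'}2\Big)\le\frac{U(x)+U(x')}2+K\eps^2E,\qquad\na U(x)\cdot(x'-x)\le U(x')-U(x)+4K\eps^2E .
\]
\end{lem}

\begin{proof}
Let $M$ be the larger of $E$ and $\max_{[x,x']}U$. On the segment, $\na^2U\ge-Kw(M)\ge-Kw(E)M/E$. Hence
\[
M\le E+\frac{Kw(E)M}{8E}|x-x'|^2\le E+\frac{K\eps^2}2M ,
\]
so $M\le2E$. Thus $\na^2U\ge-2Kw(E)$ on the segment, which gives both inequalities.
\end{proof}

\begin{lem}\label{LemDrop}
The sublevel sets of $U$ are compact. Moreover, there is $E_0\ge2$ such that, whenever $E\ge E_0$ and $U(x)\le E$,
\[
\min_{\Ball(x,R(E))}U\le(1-\delta)E .
\]
\end{lem}

\begin{proof}
Let $U(x)\le E$. Write $R=R(E)$, $\Ball=\Ball(x,R)$ and $E_*=\min_{\Ball}U$. For $x'\in\Ball$, apply Lemma \ref{LemSeg} at the level $\max(E,U(x'))$. Whether $U(x')\le E$ or $U(x')>E$, and since $K\eps^2\le\frac12$, we find
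\[
U\Big(\frac{x+x'}2\Big)\le U(x')+\frac{E-E_*}2+K\eps^2E .
\]
A change of variables then gives
\[
\mu_1\big(\Ball(x,R/2)\big)\ge e^{-N}\mu_1(\Ball),\qquad N=d+\frac{E-E_*}2+K\eps^2E .
\]
Let $\zeta(x')=(1-|x'-x|/R)_+$ and $g=\zeta^N$. Then $\int g^2\dd\mu_1\ge(4e)^{-N}\mu_1(\Ball)$. By H\"older's inequality,
\[
\int|\na g|^2\dd\mu_1\le\frac{N^2}{R^2}\Big(\int g^2\dd\mu_1\Big)^{1-1/N}\mu_1(\Ball)^{1/N}\le\frac{4eN^2}{R^2}\int g^2\dd\mu_1 .
\]
Since $g$ is supported in $\Ball$, we have $\Ent_{\mu_1}(g^2)\ge-\ln\mu_1(\Ball)\int g^2\dd\mu_1$. Assumption \ref{Hyp2} therefore gives
\begin{equation}\label{eqBall}
-\ln\mu_1(\Ball)\le\frac{8eN^2}{\rho\,w(E_*)R^2}.
\end{equation}

For fixed $E$, the right side is bounded uniformly in $x\in\{U\le E\}$. The left side tends to infinity with $|x|$. So $\{U\le E\}$ is bounded.

Now let $E$ be large and suppose that $E_*>(1-\delta)E$. Then $N\le2\delta E$ and $w(E_*)\ge w(E)/2$. So the right side of \eqref{eqBall} is at most $64e\,\eps E/\rho<E/2$. The left side is at least $(1-\delta)E-C\ln E$, a contradiction.
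\end{proof}

\begin{lem}\label{LemVol}
For $E\ge E_0$ and $U(x)\le E$, the set
\[
A(x,E)=\big\{x'\in\Ball(x,R(E)):\ U(x')\le(1-\delta/4)E\big\}
\]
has Lebesgue measure at least $cE^{-C}$.
\end{lem}

\begin{proof}
Let $v(E)$ be the infimum of $|A(x,E)|$ over $x\in\{U\le E\}$. Given such an $x$, let $x'\in\Ball(x,R(E))$ satisfy $U(x')\le(1-\delta)E$.

Suppose first that $(1-\delta)E\le E_0$. Then $x'$ lies in the compact set $\{U\le E_0\}$. By uniform continuity, $A(x,E)$ contains $\Ball(x',r_0)\cap\Ball(x,R(E))$ for a fixed $r_0>0$. So $v(E)\ge c$ in this range.

For larger $E$, let $x''\in A(x',(1-\delta)E)$. Then $|x''-x|\le2R(E)$. By Lemma \ref{LemSeg}, the value of $U$ at $(x+x'')/2$ is at most $(1-\delta/2+K\eps^2)E$, so this midpoint belongs to $A(x,E)$. Hence $v(E)\ge2^{-d}v((1-\delta)E)$, and iteration concludes.
\end{proof}

\subsection{A defective space-time inequality.}

\begin{prop}\label{PropDef}
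There is $C$ such that every path on $[0,1]$ satisfies
\[
\int\theta\Ent_\mu(F_t)\dd t\le C(1+\cD).
\]
\end{prop}

\begin{proof}
Put $E_k=(1+\eps^2)^kE_0$ and $R_k=R(E_k)$. Choose a smooth partition of unity $(\psi_k)_{k\ge0}$ on $[1,\infty)$ with $\psi_k'^2\le C\psi_k/E_k^2$, such that $\psi_k$ vanishes above $E_k$ and, for $k\ge1$, below $E_{k-2}$. Let $\mathbf 1_k$ be the indicator of $\{\psi_k(H)>0\}$. Then $\sum_k\mathbf 1_k\le2$, and on $\{\psi_k(H)>0\}$,
\begin{equation}\label{eqShell}
U\le E_k,\qquad|y|^2\le2E_k,\qquad E_k\le(1+3\eps^2)H+E_0 .
\end{equation}
For each $k$, choose a smooth partition of unity $(\zeta_{k,a})_a$ on $\R^d$, with supports of diameter at most $R_k$ and $\sum_a|\na\zeta_{k,a}|\le C/R_k$. For $i=(k,a)$ put $\chi_i=\psi_k(H)\zeta_{k,a}(x)$, and discard the indices with $\chi_i\equiv0$. Since $\cT H=0$,
\[
\cT\chi_i=\psi_k(H)\,y\cdot\na\zeta_{k,a},\qquad\na_y\chi_i=\psi_k'(H)\,\zeta_{k,a}\,y .
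\]
The force $\na U$ does not appear here, which is why we need no upper bound on it.

\emph{Estimate in one cell.} Let $m_i$ be the density attached to $\chi_i$ in Lemma \ref{LemKin}, and let $p_i=\av{\theta\chi_i}$. Pick $x_i$ with $\chi_i(x_i,\cdot)\not\equiv0$, and let $\nu_i$ be uniform on $(0,1)\times A(x_i,E_k)$. By Lemma \ref{LemVol},
\[
\int\nu_i\ln\nu_i\le C+C\ln E_k\le C+\eps^2E_k .
\]
The displacement from $m_i$ to $\nu_i$ satisfies $|B_0|\le1$ and $|b|\le2R_k$, $m_i$-a.e. By Lemma \ref{LemSeg} we may take
\[
\Gamma=(1-\delta/4+4K\eps^2)E_k-U .
\]
Let $\Pi_0=\mathbf 1_{(0,1)}\dd t\otimes\mu_1$. Lemma \ref{LemKin} gives
\begin{equation}\label{eqCell}
p_i\KL(m_i|\Pi_0)\le p_i\big((1-\delta/4+5K\eps^2)E_k+C\big)+\av{r_i},
\end{equation}
where
\[
r_i=\theta\chi_i|\na_y\ln(\chi_iF)|^2+2R_k\theta\chi_i|\xi|+(1+2R_k|y|)\big(|\theta'|\chi_i+\theta|\cT\chi_i|+\theta|\xi||\na_y\chi_i|\big).
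\]

\emph{Sum over the cells.} Fix $k$. By \eqref{eqTheta}, \eqref{eqShell}, Young's inequality and $\eps\le R_k\le\eps\sqrt{E_k}$, the five terms of $r_i$ satisfy
\begin{align*}
\textstyle\sum_a\theta\chi_i|\na_y\ln(\chi_iF)|^2&\le C\mathbf 1_k(1+|\na_y\ln F|^2),\\
\textstyle\sum_a2R_k\theta\chi_i|\xi|&\le C\mathbf 1_k|\xi|^2+\eps^2\theta\psi_k(H)E_k,\\
\textstyle\sum_a(1+2R_k|y|)\,|\theta'|\chi_i&\le C\mathbf 1_k(1+|y|^2)+\eps^2\theta\psi_k(H)E_k,\\
\textstyle\sum_a(1+2R_k|y|)\,\theta|\cT\chi_i|&\le C\mathbf 1_k(1+|y|^2),\\
\textstyle\sum_a(1+2R_k|y|)\,\theta|\xi||\na_y\chi_i|&\le C\mathbf 1_k|\xi|(1+|y|).
\end{align*}
Gaussian integration by parts gives $\av{|y|^2}=d+\av{y\cdot\na_y\ln F}$, so $\av{|y|^2}\le C(1+\cD)$.

The density $m=\sum_ip_im_i$ is the one attached to $\chi=1$. Sum \eqref{eqCell} over $i$, and use the convexity of $\KL$, \eqref{eqShell} and $K\eps^2\le\delta/100$. This gives
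\begin{align*}
\KL(m|\Pi_0)&\le(1-\delta/4+7K\eps^2)(1+3\eps^2)\av{\theta H}+C(1+\cD)\\
&\le(1-\delta/8)\int Um+C(1+\cD).
\end{align*}
On the other hand, \eqref{eqInt} and the variational formula for entropy give
\[
(1-\delta/16)\int Um\le\KL(m|\Pi_0)+C .
\]
All these quantities are finite since $F$ is bounded. Hence $\KL(m|\Pi_0)\le C(1+\cD)$. Finally,
\[
\KL(m\,|\,\theta\dd t\otimes\mu_1)=\KL(m|\Pi_0)-\int\theta\ln\theta\le\KL(m|\Pi_0),
\]
and \eqref{eqChain}, which uses no assumption on the Hessian, concludes.
\end{proof}

\subsection{Removing the defect.}

The remaining argument is of a classical type; compare \cite{Wang}.

\begin{proof}[Proof of Theorem \ref{ThmWeight}]
By Proposition \ref{PropDef} and Lemma \ref{LemInterp}, $P_1$ is bounded from $\mathbb L^p$ to $\mathbb L^{p'}$ for some $p<2<p'$. By interpolation with $\mathbb L^\infty$, it is bounded from $\mathbb L^r$ to $\mathbb L^{rp'/p}$ for all $r\ge p$. So some $P_n$ is bounded from $\mathbb L^2$ to $\mathbb L^4$.

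Next, $P_1$ is compact on $\mathbb L^2$. Indeed, since it has a kernel, it sends weak-$*$ convergent sequences of $\mathbb L^\infty$ to bounded, pointwise convergent ones. So it is compact from $\mathbb L^\infty$ to $\mathbb L^2$. And if $\|f\|_2\le1$, then $\|P_1(f\mathbf 1_{|f|>M})\|_2\le CM^{1-2/p}$, which tends to $0$ as $M\to\infty$.

The norm of $P_1$ on the mean-zero functions of $\mathbb L^2$ is therefore attained. Since the kernel is positive, Jensen's inequality is strict, and this norm is less than $1$. So there is $t_0$ such that $\|P_{t_0}h\|_4\le\frac12\|h\|_2$ whenever $\int h\dd\mu=0$. Expanding the fourth power and using $4u^3\le2u^2+2u^4$, we get
\[
\|1+P_{t_0}h\|_4^4\le1+8\|P_{t_0}h\|_2^2+3\|P_{t_0}h\|_4^4\le(1+\|h\|_2^2)^2=\|1+h\|_2^4 .
\]
Thus $P_{t_0}$ is a contraction from $\mathbb L^2$ to $\mathbb L^4$.

Interpolation with $\mathbb L^1$ gives $\|P_{t_0}f\|_{1/(1-3s/4)}\le\|f\|_{1/(1-s/2)}$ for $0\le s\le1$. For a bounded probability density $f$, differentiation at $s=0$ yields $\frac34\Ent_\mu(P_{t_0}f)\le\frac12\Ent_\mu(f)$. By truncation, $\alpha(t_0)\le2/3$.
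\end{proof}

\section{Some further remarks on the assumptions.}\label{SecRem}

We shall use the following criterion \cite[Theorem 2 and Corollary 3]{CGMZ}. Inequality \eqref{eqCGMZ2} holds if $U$ tends to infinity, $|\na^2U|\le Ce^{CU}$, and outside a compact set
\begin{equation}\label{eqCrit}
\Delta U\le\tfrac12|\na U|^2,\qquad|\na U|^2\ge cU^{1+2\eta}.
\end{equation}

\subsection{Proof of Theorem \ref{ThmCounter}.}

The potential will have a deep valley along a half-line, with narrower and narrower necks. Its slope is large everywhere at infinity, which gives \eqref{eqCGMZ2}. But a particle with inertia is unlikely to pass a narrow neck in bounded time.

\emph{The potential.} We may assume that $\Lambda$ is nondecreasing and $\Lambda(r)\le1+r$. Put $l=2/(1-2\eta)\ge2$, so that $l-2=2\eta l$. Let $r=|x|$, and let $\phi\in[0,\pi]$ be the angle between $x$ and the first basis vector.

Fix smooth functions $\beta,\psi:\R_+\to[0,1]$. The function $\beta$ equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. The function $\psi$ equals $1$ on $[1,2]$ and has support in $(\frac12,3)$. For radii with $R_1\ge100$ and $R_{n+1}\ge20R_n$, to be chosen below, set
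\[
a(r)=1-\sum_{n\ge1}\Big(1-\frac1n\Big)\psi\Big(\frac r{R_n}\Big),\qquad U(x)=r^l\exp\Big(-2l\,\beta\Big(\frac\phi{a(r)}\Big)\Big)\quad(r\ge10).
\]
Extend $U$ smoothly to $\{r<10\}$ with $U\ge1$. For $r\ge10$ we have $e^{-2l}r^l\le U\le r^l$, and
\[
r^2|\na\ln U|^2=l^2\big((1+\lambda X)^2+X^2\big),\qquad X=\frac2a\,\beta'\Big(\frac\phi a\Big),\qquad\lambda=\frac\phi a\,ra'(r).
\]
Where $X\ne0$ we have $\phi\le a$, so $|\lambda|\le3\|\psi'\|_\infty$. Since $(1+\lambda X)^2+X^2\ge(1+\lambda^2)^{-1}$, it follows that $|\na U|\ge cr^{l-1}$.

On the shell $R_n/2\le r\le3R_n$ we have $U(x)=R_n^lu_n(x/R_n)$, where the smooth positive function $u_n$ does not depend on $R_n$. So $|\na^2U|\le C_nU^{2\eta}$ there, with $C_n$ independent of $R_n$. Choose $R_n$ so large that $\Lambda(R_n/2)\ge C_n$. Outside these shells, $U$ agrees with a fixed homogeneous function of degree $l$, and $|\na^2U|\le CU^{2\eta}$.

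This proves the Hessian bound of the theorem. In particular $|\na^2U|\le Cr^{l-1}$ for large $r$. Hence \eqref{eqVillani} and \eqref{eqCrit} hold, and so does \eqref{eqCGMZ2}.

\emph{The initial laws.} Fix $T,\gamma>0$. Let $A$ be a nonempty open subset of $\{4<r<5,\ \phi<\frac12,\ |y|^2<\frac15\}$. If $d\ge3$, we also require that the angular momentum $J=x_2y_3-x_3y_2$ is at least some $c_0>0$ on $A$. Write $R=R_n$ and $E=R^l$, and let $f_n\mu$ be the uniform law on
\[
A_n=\{(Rx,\sqrt E\,y):(x,y)\in A\}.
\]
On $A_n$ we have $H\le((5e^{-2})^l+0.1)E\le0.6E$. So $\Ent_\mu(f_n)\le E$ for large $n$.

Start the process from this law, and let $\tau$ be the first time at which $H=E$. Before $\tau$ we have $|y_t|^2\le2E$ and $|x_t|\le e^2R$. It\^o's formula gives
\[
\dd H=\gamma(d-|y_t|^2)\dd t+\sqrt{2\gamma}\,y_t\cdot\dd W_t .
\]
Up to time $T\wedge\tau$, the martingale part has quadratic variation $O(E)$. By Doob's inequality, $\mathbb P(\tau\le T)\to0$ as $n\to\infty$.

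If $R\le r\le2R$ and $\phi\ge1/n$, then $U=r^l\ge E$. So, to reach $\{r\le R\}$ before $\tau$, the process must go from $r=2R$ to $r=R$ inside the neck
\[
N_n=\{R\le r\le2R,\ \phi<1/n,\ |y|^2\le2E\}.
\]
We claim that the probability of doing so before $T\wedge\tau$ tends to $0$.

\emph{The case $d\ge3$.} On $\{r\ge10\}$, the potential is invariant under rotations of the $(x_2,x_3)$-plane. Therefore $e^{\gamma t}J(x_t,y_t)$, stopped at $T\wedge\tau$ or on reaching $\{r=R\}$, is a martingale. It starts above $c_0R\sqrt E$ and has quadratic variation $O(R^2)$. With probability tending to $1$, $J$ thus stays above $\frac12c_0e^{-\gamma T}R\sqrt E$ until this stopping time. But $|J|\le2R\sqrt{2E}/n$ on $N_n$. This proves the claim.

\emph{The case $d=2$, $\eta=0$.} Here $E=R^2$, so crossing the neck takes time at least $R/\sqrt{2E}=1/\sqrt2$. For a fixed Brownian path, the flow of the equation is injective and has Jacobian $e^{-2\gamma t}$. So the Lebesgue density of $(x_t,y_t)$ is at most $e^{2\gamma t}/|A_n|$. The expected time spent in $N_n$ before $T$ is then at most $Te^{2\gamma T}|N_n|/|A_n|=O(1/n)$. Markov's inequality proves the claim.

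\emph{Conclusion.} With probability tending to $1$ we have $|x_T|>R$, and then $U(x_T)\ge e^{-2l}E$. By the variational formula for entropy,
\[
\Ent_\mu(P_Tf_n)\ge\tfrac12\mathbb E\,U(x_T)-\ln\int e^{U/2}\dd\mu_1\ge\big(\tfrac12e^{-2l}-o(1)\big)E .
\]
Hence $\alpha(T)\ge\frac12e^{-2l}$ for every $T$. Since $\alpha$ is submultiplicative, $\alpha\equiv1$. \qed

\subsection{The range of $\eta$, and examples.}

\begin{rmq}\label{RmqEta}
No smooth $U:\R^d\to[1,\infty)$ satisfies both \eqref{eqCGMZ1} and \eqref{eqCGMZ2} with $\eta>\frac12$. Suppose one does. Along the ray from $x$ in the direction $-\na U(x)$, the second derivative of $U$ is at most $KU(x)^{2\eta}$ as long as $U\le U(x)$. Since $U>0$, this forces $|\na U|^2\le2KU^{1+2\eta}$.

Put $R(E)=\eps E^{1/2-\eta}$ with $\eps$ small. If $U(x)\le E$, the gradient bound gives $U\le2E$ on $\Ball(x,R(E))$, so $\na^2U\ge-K(2E)^{2\eta}$ on this ball. This replaces Lemma \ref{LemSeg} in the proof of Lemma \ref{LemDrop}, which then holds for $w(E)=E^{2\eta}$ after decreasing $\eps$.

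Iterating Lemma \ref{LemDrop} joins any point to the compact set $\{U\le E_0\}$ by steps of length at most $R((1-\delta)^jE)$. For $\eta>\frac12$ these lengths add up to at most $CR(E_0)$. So $\R^d$ would be bounded, which is absurd. \hfill$\diamondsuit$
\end{rmq}

\begin{ex}
Let $U(x)=1+x_1^2+(x_2^2-a)^2$ on $\R^2$, with $a$ large. Condition \eqref{eqCGMZ1} requires $\eta\ge\frac14$. The Gaussian tail in $x_1$ rules out \eqref{eqCGMZ2} for every $\eta>0$. The condition $K<\rho$ of \cite{LL2} fails too, since $K=4a$ and the wells are deep. But $\mu_1$ satisfies a log-Sobolev inequality, so Theorem \ref{ThmMain} applies.
\end{ex}

\begin{ex}
Let $U(x)=x_1^4+7x_1^2x_2^2+x_2^4+e^{x_3^2}$ on $\R^3$. At $x_1=x_2=r$ the Hessian has the eigenvalue $-2r^2$, so it is not bounded from below. Because of the last term, \eqref{eqCGMZ1} fails for every $\eta\le\frac12$. However, $\na^2U\ge-C\sqrt U$, and \eqref{eqCrit} holds with $\eta=\frac14$. So Theorem \ref{ThmWeight} applies with $w(E)=\sqrt E$.
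\end{ex}

\end{document}
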